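\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title[Landau Damping without Regularity]{On Landau Damping without Regularity:
  Time Averages and a Sharp Four-Thirds Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that on the torus a time-averaged form of nonlinear Landau damping
  holds for all times and requires no derivatives of the data. Suppose that a
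  bounded solution of the Vlasov-Poisson equations in dimension $d\leq 3$ starts
  within relative entropy $\eps^2$ of a Maxwellian, or of another radially
  decreasing Penrose stable equilibrium. Then on every time interval of length
  $T$ its mean field energy is at most $C(\eps^2/T+\eps^{8/3})$. Both terms are
  optimal. Thus, whichever echoes occur, the root mean square of the field drops
  from $\eps$ to $\eps^{4/3}$ and stays there. The same bound holds for $N$
  Newtonian particles with bounded forces, up to times exponentially large in
  $N$. A qualitative version holds near inhomogeneous equilibria with trapped
  particles.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}
This article concerns the long-time behavior of rough solutions of the
Vlasov-Poisson equations
\begin{align}
  \label{eq:VP}
  \dt f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,\qquad
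  E=-\nabla W*\rho,\qquad \rho=\int f\,dv,
\end{align}
on $\T^d\times\R^d$, $d\in\{1,2,3\}$. The torus $\T^d=(\R/2\pi\Z)^d$ carries the
normalized Lebesgue measure, and $u_k$ denotes the $k$-th Fourier coefficient of
$u$ in $x$. The potential $W$ is real and even, with
\begin{align}
  \label{eq:W}
  W_0=0,\qquad |W_k|\leq A|k|^{-2}.
\end{align}
Coulomb and gravitational interaction correspond to $W_k=\pm|k|^{-2}$.

Landau \cite{Landau} and Penrose \cite{Penrose} found that for the linearization
at a stable homogeneous state $\mu(v)$ the field decays. Mouhot and Villani
\cite{MV} proved this for the nonlinear problem with small analytic data, and
their theorem has been extended down to the class Gevrey 3
\cite{BMM,GNR,IPWW}. In weaker classes chains of plasma echoes cause norm
inflation \cite{Bed,Zil} and even divergence of Sobolev norms \cite{Luo}. In
$H^s$, $s<3/2$, there are arbitrarily small BGK waves, whose field does not decay
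at all \cite{LZ}.

Zillinger \cite{Zil} separates three meanings of the word damping:
\begin{enumerate}[label={[\arabic*]}]
\item \label{item:field} relaxation of the force field, which is what
  experiments measure;
\item \label{item:weak} weak convergence of the distribution function;
\item \label{item:scatter} scattering to a solution of a linear problem.
\end{enumerate}
He shows for a linear model that \ref{item:field} can survive the failure of
\ref{item:scatter}, suggests that \ref{item:field} is the more robust
phenomenon, and asks what happens for the nonlinear equations in low regularity.

The positive results on the torus below Gevrey 3 concern special families of data
\cite{GNR2,Zil2,Luo}, bounded time intervals \cite{Zil2}, potentials with
finitely many Fourier modes \cite{FR}, or solutions which are \emph{assumed} to
stay small in $L^2_xH^s_v$, $s>3/2$ \cite{LZ}. For a general small perturbation
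of a Maxwellian in a Sobolev space, the only information on the field for all
times that we know of is Lyapunov stability: data of size $\eps$ have a field of
size $O(\eps)$. This does not express any damping.

We have two aims:
\begin{itemize}
\item We prove a form of \ref{item:field} and \ref{item:weak} which holds for
  \emph{all} small data and \emph{all} times, uses \emph{no regularity}, and
  in the case of \ref{item:field} is \emph{optimal} up to a constant.
\item We show that this form of damping extends to particle systems far beyond
  the time of validity of the mean-field limit, and to inhomogeneous equilibria.
\end{itemize}

\subsubsection*{Main Results}
We consider equilibria $\mu(v)=F(|v|^2/2)$, where $F\in C^2(\R)$ satisfies
\begin{align}
  \label{eq:F}
  \begin{split}
  &F\geq0,\qquad F'\leq0,\qquad F(e)\to\infty\ \text{ as } e\to-\infty,\\
  &|F(e)|+|F'(e)|+|F''(e)|\leq A(1+e)^{-4}\ \text{ for } e\geq0.
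  \end{split}
\end{align}
The values of $F$ for $e<0$ only enter the definition of the entropy below. We
assume the Penrose condition: for some $\theta\in(0,1]$,
\begin{align}
  \label{eq:Penrose}
  |D(k,z)|\geq\theta\ \text{ for } k\neq0,\ \operatorname{Re}z>0,\qquad
  D(k,z)=1-W_k\int\frac{ik\cdot\nabla\mu}{z+ik\cdot v}\,dv.
\end{align}
It holds for the Maxwellian $F(e)=(2\pi)^{-d/2}e^{-e}$ whenever all $W_k\geq0$,
and for gravitational interaction in a box smaller than the Jeans length
\cite{Penrose,MV}.

With $e=|v|^2/2$, the \emph{relative entropy} of $f\geq0$ is
\begin{align}
  \label{eq:sigma}
  \cS(f)=\iint\sigma\,dx\,dv,\qquad
  \sigma=\sup_{\lambda\in\R}\Big(\lambda(f-\mu)
  -\int_0^\lambda\big(F(e-\tau)-F(e)\big)\,d\tau\Big).
\end{align}
For the Maxwellian $\sigma=f\log(f/\mu)-f+\mu$, so that
$\cS(f)\leq\|(f-\mu)/\sqrt\mu\|_{L^2}^2$. Let $\cP(f)=\frac12\sum W_k|\rho_k|^2$.
Up to a constant, $\cS+\cP$ is the sum of the energy and a Casimir (see Section
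\ref{sec:entropy}), so that classical solutions conserve it.

Throughout, a \emph{solution} is a distributional solution which is weakly
continuous in time with values in $L^1$. Fix $M>F(0)$. We call a solution on
$[0,\infty)$ \emph{admissible} if $0\leq f\leq M$, its kinetic energy is locally
bounded in time, and $\cS+\cP$ never exceeds its initial value. The standard
construction of weak solutions \cite{Ars} yields an admissible solution for every
datum $0\leq f(0)\leq M$ with $\cS(f(0))<\infty$.

The following theorem collects Theorems \ref{thm:damping}, \ref{thm:optimal} and
\ref{thm:particles}.

\begin{thm}
  \label{thm:main}
  Assume \eqref{eq:W}, \eqref{eq:F} and \eqref{eq:Penrose}. There are
  $\eps_0,C>0$ such that the following holds for $0<\eps\leq\eps_0$.
  \begin{itemize}
  \item Every admissible solution with $\cS(f(0))\leq\eps^2$ is \emph{damped in
      the mean}: for all $t\geq0$ and $T>0$,
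    \begin{align}
      \label{eq:law}
      \frac1T\int_t^{t+T}\|E(s)\|_{L^2}^2\,ds
      \leq C\Big(\frac{\eps^2}{T}+\eps^{8/3}\Big).
    \end{align}
  \item Every such solution is \emph{mixed in the mean}. If
    $\psi\in C_c^\infty(\T^d\times\R^d)$ and $\int\psi\,dx=0$, then
    \eqref{eq:law} holds for $|\iint f\psi|^2$ in place of $\|E\|_{L^2}^2$, with
    a constant depending on $\psi$. Moreover, for all $\chi\in C_b^2(\R^d)$,
    \begin{align}
      \label{eq:drift}
      \Big|\iint\big(f(t+T)-f(t)\big)\chi(v)\,dx\,dv\Big|
      \leq C\|\chi\|_{C^2}\big(\eps^2+T\eps^{8/3}\big).
    \end{align}
  \item The bound \eqref{eq:law} is \emph{optimal}. If $F'(0)<0$ and $W\neq0$,
    then for every $T\geq1$ there is an admissible solution with
    $\cS(f(0))\leq\eps^2$ and
    \begin{align*}
      \frac1T\int_0^{T}\|E(s)\|_{L^2}^2\,ds
      \geq C^{-1}\Big(\frac{\eps^2}{T}+\eps^{8/3}\Big).
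    \end{align*}
  \item The bound holds for \emph{particles}. Let $\mu$ be the Maxwellian, let
    all $W_k\geq0$, and let $W$ be of class $C^2$ or the one-dimensional Coulomb
    potential. Consider $N$ Newtonian particles which are initially independent
    with a law $f_0$, $\cS(f_0)\leq\eps^2$. With probability tending to one as
    $N\to\infty$, their field satisfies \eqref{eq:law} simultaneously on all
    intervals $[t,t+T]\subset[0,e^{N\eps^2}]$.
  \end{itemize}
\end{thm}

A perturbation of size $\eps$ typically starts with a field of size $\eps$. By
\eqref{eq:law}, on every interval of length at least $\eps^{-2/3}$ the root mean
square of the field is $O(\eps^{4/3})$. In particular, the times at which an echo
reaches the size $\delta\eps$ fill at most a fraction $C\delta^{-2}\eps^{2/3}$ of
any such interval. On shorter intervals, however late, the field follows Landau's
linear theory (Proposition \ref{prop:linear}). In Theorem \ref{thm:inhom} we
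further show that near inhomogeneous equilibria the absence of linear
oscillations implies nonlinear damping in the mean, without a rate.

We stress that \eqref{eq:law} does not say that $E(t)\to0$. For the class of data
considered here that statement is false. The stationary examples which show this
are not small in $H^s$, $s>3/2$, and we do not decide whether the term
$\eps^{8/3}$ can be improved for data which are small in such a norm. The result
for particles does not cover the Coulomb force in dimensions two and three.

The closest earlier results are the following. Lin and Zeng \cite{LZ} proved
integrated-in-time decay for the linearized problem with rough data, and used it
for their conditional nonlinear result. Zhao and Zi \cite{ZZ} proved a space-time
bound on the field for rough data of size $\eps\ll\nu^{1/2}$ in the presence of
Fokker-Planck collisions of strength $\nu$. At their threshold the dissipation
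time $\nu^{-1/3}$ equals our time $\eps^{-2/3}$. In an unbounded channel, Guo and
Luo \cite{GL} obtained inviscid damping without derivatives by a mechanism other
than phase mixing. For particles, the classical mean-field limit \cite{Dob} is
valid for times of order $\log N$, and Caglioti and Rousset \cite{CR} reached
powers of $N$ for perturbations which vanish as $N\to\infty$.

Our tools are classical, and the proofs are short. We use the energy-Casimir
method \cite{HMRW}, a splitting of fluctuations of small entropy in the spirit of
\cite{BGL}, and the $L^2$ averaging lemmas of \cite{GLPS,DL}. The new point is
that an averaging lemma, used on the time scale $\eps^{-2/3}$, makes the
nonlinearity perturbative in a norm which the conservation laws control. The
argument can therefore be restarted at any time without loss, and no individual
echo has to be tracked.

The article is organized as follows:
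\begin{itemize}
\item In Section \ref{sec:entropy} we extract from the entropy the bounds which
  hold for all times.
\item In Section \ref{sec:echoes} we explain why time averages are insensitive to
  echo chains, and treat a model problem.
\item In Section \ref{sec:damping} we prove damping and mixing in the mean.
\item In Section \ref{sec:optimal} we show that both terms in \eqref{eq:law} are
  attained.
\item In Sections \ref{sec:particles} and \ref{sec:inhom} we treat particle
  systems and inhomogeneous equilibria.
\end{itemize}
Implicit constants depend only on $d,F,W,\theta$ and $M$, unless stated otherwise.

\section{Entropy and the Size of a Perturbation}
\label{sec:entropy}

Let $\Psi(a)=\int_a^\infty F$ and $G(s)=\sup_{a\in\R}(-sa-\Psi(a))$. By
\eqref{eq:F} the function $G$ is finite on $[0,\infty)$. Substituting
$a=e-\lambda$ in \eqref{eq:sigma} gives
\begin{align}
  \label{eq:Casimir}
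  \sigma=G(f)+ef+\Psi(e),
\end{align}
which identifies $\cS+\cP$ as an energy-Casimir functional.

The density $\sigma$ controls $h=f-\mu$ quadratically where $h$ is small, and at
least linearly elsewhere. To quantify this, for $0<\delta\leq1$ we set
\begin{align*}
  w_\delta(v)=\sup_{|\tau|\leq\delta}|F'(e+\tau)|+\delta\langle v\rangle^{-8}
  \lesssim\langle v\rangle^{-8}.
\end{align*}

\begin{lem}[Splitting]
  \label{lem:split}
  Write $h=\sqrt{w_\delta}\,g+r$ with $r=h\,1_{|h|>\delta w_\delta}$, and let
  $n=\int|r|\,dv$. Then
  \begin{align}
    \label{eq:split}
    \|g\|_{L^2}^2\leq2\cS(f),\qquad \|r\|_{L^1}\leq\tfrac2\delta\cS(f),\qquad
    \iint|v|^2f\lesssim1+\cS(f).
  \end{align}
  If $f\leq M$, then also $\|n\|_{L^q}\lesssim_\delta\cS(f)^{1/q}$ for
  $1\leq q\leq5/3$.
\end{lem}

\begin{proof}
  For $|\lambda|\leq\delta$ the integral in \eqref{eq:sigma} is at most
  $w_\delta\lambda^2/2$. If $|h|\leq\delta w_\delta$, the choice
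  $\lambda=h/w_\delta$ gives $\sigma\geq h^2/(2w_\delta)$. Otherwise the choice
  $\lambda=\delta\operatorname{sgn}h$ gives $\sigma\geq\delta|h|/2$. This proves
  the first two bounds, and $n\leq2s/\delta$ with $s(x)=\int\sigma\,dv$.

  The choice $\lambda=|v|^2/4$ gives $\sigma\geq f|v|^2/4-\Psi(|v|^2/4)$, and
  $\Psi(|v|^2/4)\lesssim\langle v\rangle^{-6}$ is integrable. Hence
  $\int|v|^2f\,dv\lesssim1+s$, which proves the third bound. If $f\leq M$, we
  split the velocity integral at $|v|=(1+s)^{1/5}$ and find
  $\rho\lesssim(1+s)^{3/5}$, because $d\leq3$. Since $n\leq\rho+\int\mu$, it
  follows that $n\lesssim_\delta\min(s,s^{3/5})\leq s^{1/q}$.
\end{proof}

Unless $\delta$ is mentioned we take $\delta=1$ and write $w=w_1$. We denote by
$E^g$ and $E^r$ the fields generated by $\sqrt w\,g$ and by $r$.

\begin{lem}[Bounds on the Field]
  \label{lem:field}
  Let $\cS(f)\leq\eps^2\leq1$, and suppose that $f\leq M$ or that
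  $\nabla W\in L^\infty$. Then
  \begin{align*}
    \|E^g\|_{H^1}\lesssim\eps,\qquad \|E^r\|_{L^2}\lesssim\eps^{5/3},\qquad
    \|Er\|_{L^1}\lesssim\eps^{8/3}.
  \end{align*}
\end{lem}

\begin{proof}
  The first bound follows from \eqref{eq:W} and
  $\|\int\sqrt w\,g\,dv\|_{L^2}^2\leq\|w\|_{L^1}\|g\|_{L^2}^2$. If
  $\nabla W\in L^\infty$, then $\|E^r\|_{L^\infty}\lesssim\eps^2$ and
  $\|E\|_{L^\infty}\lesssim\eps$, which suffices.

  Let $f\leq M$. Since $d\leq3$, we have $H^1\subset L^6$ and
  $H^{1/2}\subset L^3$. By \eqref{eq:W}, duality and Lemma \ref{lem:split},
  \begin{align*}
    \|E^r\|_{L^2}\lesssim\|n\|_{L^{6/5}}\lesssim\eps^{5/3},\qquad
    \|E^r\|_{L^3}\lesssim\|n\|_{L^{3/2}}\lesssim\eps^{4/3}.
  \end{align*}
  Therefore $\int|E|n\leq\|E^g\|_{L^6}\|n\|_{L^{6/5}}
  +\|E^r\|_{L^3}\|n\|_{L^{3/2}}\lesssim\eps^{8/3}$.
\end{proof}

The next statement is the usual Lyapunov stability. We include the proof because
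we allow both signs of $W_k$.

\begin{prop}[Lyapunov Stability]
  \label{prop:Lyapunov}
  If $\eps$ is small, every admissible solution with $\cS(f(0))\leq\eps^2$
  satisfies $\cS(f(t))\lesssim\eps^2$ for all $t\geq0$.
\end{prop}

\begin{proof}
  For real $z>0$,
  \begin{align*}
    D(k,z)=1+W_k\int|F'(e)|\frac{(k\cdot v)^2}{z^2+(k\cdot v)^2}\,dv
  \end{align*}
  is real and tends to $1$ as $z\to\infty$. By \eqref{eq:Penrose} it is at least
  $\theta$. Letting $z\to0$ we obtain $a\int|F'(e)|\,dv\leq1-\theta$, where
  $a=\sup_k(-W_k)_+$. By dominated convergence we can fix $\delta$ with
  $a\int w_\delta\leq1-\theta/2$.

  Let $Q=\frac12\sum(-W_k)_+|\rho_k|^2$. By Lemma \ref{lem:split} and
  $L^{6/5}\subset H^{-1}$,
  \begin{align*}
    Q^{1/2}\leq\big((1-\theta/2)\cS\big)^{1/2}+C\cS^{5/6}.
  \end{align*}
  Hence there is $s_0>0$ such that $Q\leq(1-\theta/4)\cS$ whenever $\cS\leq s_0$.
  In the same way $|\cP(f(0))|\lesssim\eps^2$, so admissibility gives
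  $\cS(f(t))\leq C\eps^2+Q(t)$. For small $\eps$, the bound $Q(t)\leq s_0/2$ thus
  implies $\cS(f(t))\leq s_0$ and then
  $Q(t)\leq\cS(f(t))\leq4C\eps^2/\theta<s_0/4$. Finally, $Q$ is continuous in
  $t$, since $\rho$ is weakly continuous and locally bounded in
  $L^{5/3}\subset H^{-1/2}$. As $Q(0)\leq\eps^2$, the claim follows by continuity.
\end{proof}

\section{Echoes, Trapping and Time Averages}
\label{sec:echoes}

We begin with a heuristic discussion. An echo chain amplifies a high-frequency
perturbation by a factor which grows without bound as its frequency increases. It
does so by transferring $L^2$ mass from the low-frequency part of the solution to
modes which are about to unmix. The total mass available is $\eps^2$. For free
transport in one dimension Plancherel's theorem gives
\begin{align*}
  \int_\R|\rho_k(t)|^2\,dt=\frac{2\pi}{|k|}\|f_k(0)\|_{L^2}^2,
\end{align*}
so each portion of this mass contributes to the field only once. To contribute
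again it has to be rearranged by the force. A field of size $a$ does this in the
trapping time $T\approx a^{-1/2}$ of O'Neil \cite{ONeil}. We thus expect
$a^2\cdot a^{-1/2}\lesssim\eps^2$, that is, $a\lesssim\eps^{4/3}$.

To make this rigorous we use a Duhamel formula which discounts the past at a rate
$\gamma$ of our choice. Let $I=[t_0,t_0+T]$. For $k\neq0$ and
$\chi\in C^1_b(\R^d)$ we write
\begin{align*}
  \rho_k^\chi=\int\chi h_k\,dv,\qquad
  J_k^\chi(\tau)=W_k\int\chi\, ik\cdot\nabla\mu\,e^{-ik\cdot v\tau}\,dv,
\end{align*}
and we omit the superscript if $\chi=1$.

\begin{lem}[Discounted Duhamel Formula]
  \label{lem:Duhamel}
  Let $f$ be a solution on $I$ such that $f$ and $Ef$ are bounded in $L^1$ and
  $E$ is bounded in $L^2$. For $\gamma\geq0$ and $t\in I$,
  \begin{align}
    \label{eq:Duhamel}
    \rho_k^\chi(t)=S_k^\chi(t)
    +\int_{t_0}^te^{-\gamma(t-s)}J_k^\chi(t-s)\rho_k(s)\,ds,
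  \end{align}
  where, with $z=\gamma+ik\cdot v$,
  \begin{align}
    \label{eq:source}
    \begin{split}
    S_k^\chi(t)&=\int\chi e^{-z(t-t_0)}h_k(t_0)\,dv
    +\gamma\int_{t_0}^t\!\int\chi e^{-z(t-s)}h_k(s)\,dv\,ds\\
    &\quad+\int_{t_0}^t\!\int e^{-z(t-s)}
    \big(\nabla\chi-ik(t-s)\chi\big)\cdot(Eh)_k(s)\,dv\,ds.
    \end{split}
  \end{align}
\end{lem}

\begin{proof}
  We have $(\partial_s+ik\cdot v)h_k=W_k\rho_k\,ik\cdot\nabla\mu
  -\nabla_v\cdot(Eh)_k$. Test this on $[t_0,t]$ with $\chi(v)e^{-z(t-s)}$, first
  for compactly supported $\chi$. The resulting identity contains no velocity
  moments, so it extends to $\chi\in C_b^1$ by dominated convergence.
\end{proof}

The terms in \eqref{eq:source} are estimated by the $L^2$ averaging lemma
\cite{GLPS,DL}, in which we keep track of $\gamma$.

\begin{lem}[Averaging]
  \label{lem:average}
  Let $\omega\geq0$ be a weight on $\R^d$ whose integrals over affine hyperplanes
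  are uniformly bounded (for $d=1$ this means that $\omega$ is bounded). Let
  $u\in L^2(\R^d)$ and $U\in L^2(I\times\R^d)$, with $\sqrt\omega\,u$ and
  $\sqrt\omega\,U$ integrable. Then for $k\neq0$, $\gamma>0$ and $j\in\{0,1\}$,
  \begin{align*}
    \Big\|\int e^{-z(t-t_0)}\sqrt\omega\,u\,dv\Big\|_{L^2(I)}
    &\lesssim_\omega|k|^{-1/2}\|u\|_{L^2},\\
    \Big\|\int_{t_0}^t\!\int(t-s)^je^{-z(t-s)}\sqrt\omega\,U(s)\,dv\,ds
    \Big\|_{L^2(I)}&\lesssim_\omega|k|^{-1/2}\gamma^{-j-1/2}\|U\|_{L^2}.
  \end{align*}
\end{lem}

\begin{proof}
  Let $\bar u(p)$ be the integral of $\sqrt\omega\,u$ over
  $\{k\cdot v=|k|p\}$. By Cauchy-Schwarz,
  $\|\bar u\|_{L^2}\lesssim\|u\|_{L^2}$. Up to a factor of modulus at most one,
  the first integral is the Fourier transform of $\bar u$ at $|k|(t-t_0)$. The
  first bound follows from Plancherel's theorem.

  For the second bound extend $U$ by zero and take the Fourier transform in time,
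  with dual variable $\xi$. The result is
  $\int\sqrt\omega\,\hat U(\xi,v)(z+i\xi)^{-j-1}dv$. Now use Cauchy-Schwarz in
  $v$, Plancherel's theorem in $\xi$, and
  \begin{align*}
    \int\frac{\omega(v)\,dv}{(\gamma^2+(\xi+k\cdot v)^2)^{j+1}}
    \lesssim|k|^{-1}\gamma^{-2j-1}.&\qedhere
  \end{align*}
\end{proof}

\subsection{A Model Problem}
\label{sec:model}
Consider the setting of \cite{Zil}, namely $d=1$, $\mu=0$ and $W_k=\pm k^{-2}$.
Let $f$ be a solution which is bounded in $L^1$ and satisfies
$\|f(t)\|_{L^2}\leq\eps$, and let $X=\|E\|_{L^2(I\times\T)}$. Here $J_k=0$ and
$\|(Ef)_k\|_{L^2_v}\leq\eps\|E\|_{L^2}$. The two lemmas, with $\omega=1$ and a
rate $\gamma_k$ depending on $k$, give
\begin{align*}
  \|\rho_k\|_{L^2(I)}\lesssim|k|^{-1/2}\|f_k(t_0)\|_{L^2}
  +|k|^{-1/2}\gamma_k^{1/2}\|f_k\|_{L^2(I\times\R)}
  +|k|^{1/2}\gamma_k^{-3/2}\eps X.
\end{align*}
We take $\gamma_k=\gamma k^2$, divide by $|k|$ and sum in $\ell^2$:
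\begin{align*}
  X\lesssim\eps+(\gamma T)^{1/2}\eps+\gamma^{-3/2}\eps X.
\end{align*}
The last term contains the entire nonlinearity, including all echoes. It is
absorbed if $\gamma$ is a large multiple of $\eps^{2/3}$, and then
$X^2\lesssim\eps^2+T\eps^{8/3}$. In the general case we also have to handle the
response of the background and the remainder $r$.

\section{Damping on Every Time Interval}
\label{sec:damping}

We first use the Penrose condition to solve \eqref{eq:Duhamel}.

\begin{lem}[Response of the Background]
  \label{lem:response}
  Let $\gamma>0$, $k\neq0$ and $u\in L^2(I)$, and write
  $\mathcal J^\chi u(t)=\int_{t_0}^te^{-\gamma(t-s)}J_k^\chi(t-s)u(s)\,ds$. Then,
  uniformly in $\gamma$, $k$ and $I$,
  \begin{align*}
    \|u\|_{L^2(I)}\leq\theta^{-1}\|u-\mathcal Ju\|_{L^2(I)},\qquad
    \|\mathcal J^\chi u\|_{L^2(I)}\lesssim\|\chi\|_{C^1}\|u\|_{L^2(I)}.
  \end{align*}
\end{lem}

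\begin{proof}
  Under the Laplace transform, $1-\mathcal J$ acts on $L^2(t_0,\infty)$ as
  multiplication by $D(k,\gamma+\cdot)$. The reciprocal of this function is
  analytic and bounded by $\theta^{-1}$ on the right half-plane. By the
  Paley-Wiener theorem $1-\mathcal J$ has a causal inverse of norm at most
  $\theta^{-1}$. Causality allows us to restrict this bound to $I$.

  Let $m(p)$ be the integral of $\chi\,k\cdot\nabla\mu/|k|$ over
  $\{k\cdot v=|k|p\}$. By \eqref{eq:F},
  $\|m\|_{L^1}+\|m\|_{W^{1,\infty}}\lesssim\|\chi\|_{C^1}$. The values of the
  multiplier of $\mathcal J^\chi$ have the form $W_k\int m(p)(p-\zeta)^{-1}dp$
  with $\zeta\notin\R$. Subtracting $m(\operatorname{Re}\zeta)$ on
  $\{|p-\operatorname{Re}\zeta|\leq1\}$ shows that they are $O(\|\chi\|_{C^1})$.
\end{proof}

Given $\eps$ we set
\begin{align*}
  K=\eps^{-2/3},\qquad
  \|u\|_*^2=\sum_{0<|k|\leq K}|k|^{-1}\|u_k\|_{L^2(I)}^2 .
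\end{align*}
The following proposition uses only a bound on the entropy, and no conservation
law. This will matter in Section \ref{sec:particles}.

\begin{prop}[One Time Interval]
  \label{prop:window}
  There are $\eps_1,C_1>0$ with the following property. Let $\eps\leq\eps_1$ and
  let $f\geq0$ be a solution on $I$ with $\cS(f(t))\leq\eps^2$ for all $t\in I$.
  Suppose that $f\leq M$ or that $\nabla W\in L^\infty$. Then
  \begin{align}
    \label{eq:window}
    \int_I\|E\|_{L^2}^2\,dt\leq C_1(\eps^2+T\eps^{8/3}),\qquad
    \|\rho^\chi\|_*^2\lesssim\|\chi\|_{C^1}^2(\eps^2+T\eps^{8/3}).
  \end{align}
\end{prop}

\begin{proof}
  By Lemmas \ref{lem:split} and \ref{lem:field} the quantity
  $X=\|E\|_{L^2(I\times\T^d)}$ is finite and Lemma \ref{lem:Duhamel} applies. Let
  $\|\chi\|_{C^1}\leq1$. For the mode $k$ we use the rate
  \begin{align*}
    \gamma_k=\gamma|k|^2,\qquad\gamma=\beta\eps^{2/3},
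  \end{align*}
  where $\beta\geq1$ is fixed below and $\eps_1$ is then chosen so that
  $\gamma\leq1$. Until $\beta$ is fixed, the constants do not depend on it.

  Insert $h=\sqrt w\,g+r$ into \eqref{eq:source}. For the terms containing $g$ we
  use Lemma \ref{lem:average} with $\omega=w$, together with
  \begin{align*}
    \|(Eg)_k(s)\|_{L^2_v}\leq\|E(s)\|_{L^2}\|g(s)\|_{L^2}
    \lesssim\eps\|E(s)\|_{L^2}.
  \end{align*}
  The terms containing $r$ are bounded pointwise in $t$, using
  $\|r\|_{L^1}\lesssim\eps^2$ and $\|Er\|_{L^1}\lesssim\eps^{8/3}$. We obtain
  \begin{align}
    \label{eq:mode}
    \begin{split}
    \|S_k^\chi\|_{L^2(I)}&\lesssim|k|^{-1/2}\|g_k(t_0)\|_{L^2}
    +|k|^{-1/2}\gamma_k^{1/2}\|g_k\|_{L^2(I\times\R^d)}\\
    &\quad+\big(|k|^{-1/2}\gamma_k^{-1/2}+|k|^{1/2}\gamma_k^{-3/2}\big)\eps X\\
    &\quad+T^{1/2}\Big(\eps^2
    +\big(\gamma_k^{-1}+|k|\gamma_k^{-2}\big)\eps^{8/3}\Big).
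    \end{split}
  \end{align}
  The coefficient of $\eps X$ is at most $2\gamma^{-3/2}|k|^{-3/2}$, and
  $\gamma_k^{-1}+|k|\gamma_k^{-2}\leq2\gamma^{-2}|k|^{-2}$. Since $d\leq3$, we
  have $\sum_{k\neq0}|k|^{-4}<\infty$ and
  $\sum_{0<|k|\leq K}|k|^{-1}\lesssim K^2$. Using Parseval's identity for the
  first line of \eqref{eq:mode}, we find
  \begin{align}
    \label{eq:summed}
    \begin{split}
    \|S^\chi\|_*&\lesssim\eps+(\gamma T)^{1/2}\eps+\gamma^{-3/2}\eps X
    +T^{1/2}\big(\eps^2K+\gamma^{-2}\eps^{8/3}\big)\\
    &\lesssim\eps+(\beta T)^{1/2}\eps^{4/3}+\beta^{-3/2}X.
    \end{split}
  \end{align}
  By \eqref{eq:Duhamel} and Lemma \ref{lem:response}, the same bound holds first
  for $\|\rho\|_*$ and then for $\|\rho^\chi\|_*$.

  The part $E_{>K}$ of the field with frequencies $|k|>K$ is small at each fixed
  time. Indeed, by Lemma \ref{lem:field},
  \begin{align}
    \label{eq:high}
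    \|E_{>K}(t)\|_{L^2}\leq K^{-1}\|E^g\|_{H^1}+\|E^r\|_{L^2}
    \lesssim\eps^{5/3}.
  \end{align}
  Since $|E_k|\leq A|k|^{-1}|\rho_k|$, we conclude that
  \begin{align*}
    X\lesssim\|\rho\|_*+T^{1/2}\eps^{5/3}
    \lesssim\eps+(\beta T)^{1/2}\eps^{4/3}+\beta^{-3/2}X.
  \end{align*}
  We fix $\beta$ so large that the last term is absorbed. This proves the first
  bound in \eqref{eq:window}. Inserting it into \eqref{eq:summed} proves the
  second.
\end{proof}

\begin{thm}[Damping and Mixing in the Mean]
  \label{thm:damping}
  For small $\eps$, every admissible solution with $\cS(f(0))\leq\eps^2$
  satisfies the first two statements of Theorem \ref{thm:main}.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:damping}]
  By Proposition \ref{prop:Lyapunov}, after multiplying $\eps$ by a constant we
  may assume that $\cS(f(t))\leq\eps^2$ for all $t$. Then Proposition
  \ref{prop:window} applies on every interval $I$ and gives \eqref{eq:law}.

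  Let $Y=\eps+T^{1/2}\eps^{4/3}$. For all $k\neq0$,
  \begin{align*}
    \|\rho_k^\chi\|_{L^2(I)}\lesssim|k|^{1/2}\|\chi\|_{C^1}Y.
  \end{align*}
  For $|k|\leq K$ this follows from \eqref{eq:window}. For $|k|>K$ it follows
  from $\|h\|_{L^1}\lesssim\eps\leq|k|^{1/2}\eps^{4/3}$. If $\int\psi\,dx=0$,
  then $\iint f\psi=\sum_{k\neq0}\rho_k^{\psi_{-k}}$, and summing over $k$ proves
  the statement about $\psi$.

  For \eqref{eq:drift} let $\|\chi\|_{C^2}\leq1$. Since $E$ has mean zero,
  \begin{align*}
    \frac{d}{dt}\iint f\chi=\iint E\cdot\nabla\chi\,h
    =\int E\cdot y\,dx+O(\eps^{8/3}),\qquad y=\int\nabla\chi\sqrt w\,g\,dv,
  \end{align*}
  by Lemma \ref{lem:field}. As $\|y\|_{L^2}\lesssim\eps$, the frequencies $|k|>K$
  contribute $O(\eps^{8/3})$ by \eqref{eq:high}. For the remaining ones we use
  $y_k=\rho_k^{\nabla\chi}+O(\eps^2)$:
  \begin{align*}
    \int_I\sum_{0<|k|\leq K}|E_k||y_k|\,dt
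    \lesssim\|\rho\|_*\big(\|\rho^{\nabla\chi}\|_*+T^{1/2}\eps^2K\big)
    \lesssim Y^2.&\qedhere
  \end{align*}
\end{proof}

The same estimates show that the mechanism behind \eqref{eq:law} is Landau's.
Let $E^{\mathrm{lin}}$ be the field of the solution of the linearized equations
which equals $f(t_0)-\mu$ at time $t_0$.

\begin{prop}[Linear Theory at Late Times]
  \label{prop:linear}
  In the setting of Theorem \ref{thm:damping}, for all $t_0\geq0$ and
  $T\leq\eps^{-2/3}$,
  \begin{align*}
    \sup_{k\neq0}\|E_k-E_k^{\mathrm{lin}}\|_{L^2(t_0,t_0+T)}
    \lesssim\eps\,(\eps^{2/3}T)^{3/2}.
  \end{align*}
\end{prop}

\begin{proof}
  The difference $\rho_k-\rho_k^{\mathrm{lin}}$ solves \eqref{eq:Duhamel} with
  $\chi=1$, $\gamma=0$ and only the last term of \eqref{eq:source} as a source.
  Multiplying by $e^{-(t-t_0)/T}$ gives the same equation with $\gamma=1/T$ and
  with $Eh$ replaced by $e^{-(s-t_0)/T}Eh$. By Lemma \ref{lem:response} and the
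  estimates leading to \eqref{eq:mode},
  \begin{align*}
    \|\rho_k-\rho_k^{\mathrm{lin}}\|_{L^2(I)}
    \lesssim|k|^{1/2}T^{3/2}\eps X+|k|T^{5/2}\eps^{8/3}.
  \end{align*}
  It remains to use $X\lesssim\eps$ and $|kW_k|\leq A|k|^{-1}$.
\end{proof}

\section{BGK Waves and Optimality}
\label{sec:optimal}

We now show that neither term in \eqref{eq:law} can be lowered. For the second
term we use the Abel inversion of Bernstein, Greene and Kruskal \cite{BGK}. The
resulting wave modifies $\mu$ by an amount $u$ on a velocity range of width $u$,
which is the scaling found by Lin and Zeng \cite{LZ}.

\begin{thm}[Optimality]
  \label{thm:optimal}
  Let $F'(0)<0$ and $W_l\neq0$ for some $l\in\Z^d$. For every small $\eps$ there
  exist
  \begin{itemize}
  \item a stationary admissible solution with $\cS(f)\leq\eps^2$ and
    $\|E\|_{L^2}^2\gtrsim\eps^{8/3}$;
  \item an admissible solution with $\cS(f(0))\leq\eps^2$ and
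    $\int_0^1\|E\|_{L^2}^2\,dt\gtrsim\eps^2$.
  \end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
  If $f=F(e+a)$ at some point, with $|a|\leq1$, the supremum in \eqref{eq:sigma}
  is attained at $\lambda=-a$. The integral in \eqref{eq:sigma} is nonnegative,
  so at this point
  \begin{align}
    \label{eq:upper}
    \sigma\leq|a|\,|F(e+a)-F(e)|\leq wa^2.
  \end{align}
  The function $R(a)=\int F(e+a)\,dv$ is $C^1$ near zero, and $R'(0)<0$.

  For small $u>0$ let $\phi(x)=u^2(1+\cos(l\cdot x))$. Decompose $v=(p,v')$ into
  its components along and across $l$. Define $b(y)=0$ for $y\leq0$ and
  \begin{align*}
    b(y)=\frac1{\pi\sqrt2}\int_0^y\frac{q(\tau)\,d\tau}{\sqrt{y-\tau}}
    \quad(0\leq y\leq2u^2),\qquad q(\tau)=R'(2u^2-\tau)-\frac1{W_l}.
  \end{align*}
  Then $b$ is continuous and $|b|\lesssim u$. Let $\zeta(v')$ be a fixed smooth
  function of integral one, supported in a small ball around zero ($\zeta=1$ if
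  $d=1$), and set
  \begin{align*}
    f=F(e+\phi)+b\big(2u^2-\phi-p^2/2\big)\zeta(v').
  \end{align*}
  This function is constant along the trajectories of the force $-\nabla\phi$.
  With $a=2u^2-\phi\in[0,2u^2]$, the density of the second term is
  \begin{align*}
    \sqrt2\int_0^a\frac{b(y)\,dy}{\sqrt{a-y}}=\int_0^aq(\tau)\,d\tau
    =R(2u^2)-R(\phi)-\frac a{W_l}.
  \end{align*}
  Hence $\rho=\mathrm{const}+u^2\cos(l\cdot x)/W_l$ and $E=-\nabla\phi$. So $f$ is
  a stationary solution with $\|E\|_{L^2}^2=|l|^2u^4/2$.

  The second term of $f$ is supported in a set of measure $O(u)$, on which $e$
  lies well inside an interval where $F'\leq F'(0)/2$. On this set
  $f=F(e)+O(u)$, and therefore $f=F(e+a')$ with $|a'|\lesssim u$. Thus
  $0\leq f\leq M$ for small $u$, and \eqref{eq:upper} gives
  $\cS(f)\lesssim u^4+u^3$. The first claim follows with $u=c\eps^{2/3}$ and $c$
  small.

  For the second claim take an admissible solution with
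  $f(0)=F(e+c\eps\cos(l\cdot x))$. By \eqref{eq:upper}, $\cS(f(0))\leq\eps^2$ for
  small $c$, and $|\rho_l(0)|\gtrsim\eps$ because $R'(0)\neq0$. By Proposition
  \ref{prop:Lyapunov} and \eqref{eq:split},
  \begin{align*}
    |\dt\rho_l|\lesssim\iint|v||h|
    \lesssim\|g\|_{L^2}+\|r\|_{L^1}^{1/2}\Big(\iint|v|^2(f+\mu)\Big)^{1/2}
    \lesssim\eps.
  \end{align*}
  Hence $|E_l(t)|\gtrsim\eps$ on an initial interval whose length does not depend
  on $\eps$.
\end{proof}

For given $T\geq1$ one of these two solutions yields the third statement of
Theorem \ref{thm:main}.

\section{Damping for Newtonian Particles}
\label{sec:particles}

In this section $\mu$ is the Maxwellian, all $W_k\geq0$, and either
$W\in C^2(\T^d)$ or $d=1$ and $W_k=k^{-2}$. In both cases $\nabla W$ is bounded
and continuous away from the origin, and we set $\nabla W(0)=0$. We consider
\begin{align}
  \label{eq:Newton}
  \dot x_i=v_i,\qquad \dot v_i=E_N(t,x_i),\qquad
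  E_N(t,x)=-\frac1N\sum_{j=1}^N\nabla W(x-x_j(t)).
\end{align}
The flow preserves the energy and the Lebesgue measure. In the Coulomb case the
force is of bounded variation and the flow is defined almost everywhere
\cite{Amb}; we discard the exceptional null set.

On the time scales of interest we cannot compare \eqref{eq:Newton} with one
solution of \eqref{eq:VP}. Instead we use that Proposition \ref{prop:window}
holds for \emph{all} solutions of small entropy, so that a different one may be
used on each interval. A violation of \eqref{eq:window} is then exponentially
unlikely in thermal equilibrium. We transfer this fact to our initial law by
means of the invariance of the Gibbs measure, as is customary for hydrodynamic
limits \cite{GPV}.

\begin{thm}[Particles]
  \label{thm:particles}
  There are $\eps_0,C>0$ such that the following holds for $\eps\leq\eps_0$. Let
  the $(x_i(0),v_i(0))$ be independent, with a common probability density $f_0$
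  satisfying $\cS(f_0)\leq\eps^2$. With probability tending to one as
  $N\to\infty$,
  \begin{align*}
    \int_I\|E_N\|_{L^2}^2\,dt\leq C\big(\eps^2+|I|\eps^{8/3}\big)
    \quad\text{for all intervals } I\subset[0,e^{N\eps^2}].
  \end{align*}
\end{thm}

The invariant Gibbs measure is
\begin{align*}
  \mathbb G_N=Z_N^{-1}e^{-U_N}\mu^{\otimes N},\qquad
  U_N=\frac1{2N}\sum_{i\neq j}W(x_i-x_j).
\end{align*}
Since $W_k\geq0$, we have $U_N\geq-W(0)/2$. Together with Jensen's inequality this
gives
\begin{align}
  \label{eq:Gibbs}
  1\leq Z_N\leq e^{W(0)/2},\qquad \mathbb G_N\leq e^{W(0)/2}\mu^{\otimes N}.
\end{align}
On probability measures $\cS$ is the usual entropy relative to $\mu\,dx\,dv$. We
equip these measures with the bounded Lipschitz distance and use Sanov's theorem
\cite[Theorem 6.2.10]{DZ} in the following form. The sublevel sets of $\cS$ are
compact, and for every closed set $\Gamma$ the empirical measure $\nu$ satisfies
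$\limsup_NN^{-1}\log\mu^{\otimes N}(\nu\in\Gamma)\leq-\inf_\Gamma\cS$.

\begin{lem}[Cost of an Undamped Interval]
  \label{lem:cost}
  Let $\bar\eps\leq\eps_1$ and let $T$ be a positive integer. Let
  $\mathcal B_{N,T}$ be the set of initial configurations for which
  \begin{align*}
    \int_0^T\|E_N\|_{L^2}^2\,dt\geq2C_1(\bar\eps^2+T\bar\eps^{8/3}).
  \end{align*}
  Then $\limsup_NN^{-1}\log\mathbb G_N(\mathcal B_{N,T})\leq-\bar\eps^2$.
\end{lem}

\begin{proof}
  Let $\cK=\{\cS\leq\bar\eps^2\}$. Let $\mathcal A_{N,m}$ be the set of initial
  configurations whose empirical measure has distance less than $1/m$ from $\cK$
  at each of the times $j/m\in[0,T]$, $j\in\Z$. By the invariance of
  $\mathbb G_N$, \eqref{eq:Gibbs} and Sanov's theorem, for each fixed $m$ the
  complement of $\mathcal A_{N,m}$ satisfies the asserted bound. It thus suffices
  to find $m$ such that $\mathcal A_{N,m}\cap\mathcal B_{N,T}=\emptyset$ for all
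  $N$.

  Suppose that there is no such $m$. Then for each $m$ there is a trajectory, with
  some number of particles, which lies in both sets. Let $\nu_m(t)$ be its
  empirical measure. For $\psi\in C^1_c$ and almost every $t$,
  \begin{align}
    \label{eq:Klimontovich}
    \frac d{dt}\int\psi\,d\nu_m=\int v\cdot\nabla_x\psi\,d\nu_m
    -\iint\nabla W(x-x')\cdot\nabla_v\psi(x,v)\,d\nu_m(x,v)\,d\nu_m(x',v').
  \end{align}
  The right-hand side is bounded uniformly in $m$ and $t$. By the
  Arzel\`a-Ascoli theorem, along a subsequence $\nu_m(t)$ converges vaguely to a
  limit $f(t)$, uniformly in $t$. Approximating $t$ by times $j/m$ and using the
  compactness of $\cK$, we see that $f(t)\in\cK$ for every $t$. In particular
  $f(t)$ is a probability density and the convergence is narrow. Since $\cK$ is
  uniformly integrable, $f$ is weakly continuous in $L^1$.

  The last integrand in \eqref{eq:Klimontovich} is bounded and continuous outside
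  $\{x=x'\}$, which is a null set for $f(t)\otimes f(t)$. Hence we may pass to the
  limit, and $f$ solves \eqref{eq:VP}. Since $\sum|kW_k|^2<\infty$, dominated
  convergence shows that the fields converge in $L^2([0,T]\times\T^d)$. So $f$
  violates \eqref{eq:window}, although $\cS(f(t))\leq\bar\eps^2$ on $[0,T]$ and
  $\nabla W\in L^\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:particles}]
  Let $\mathbb P_N=f_0^{\otimes N}$. By \eqref{eq:Gibbs} and the law of large
  numbers,
  \begin{align*}
    \frac1N\log\frac{d\mathbb P_N}{d\mathbb G_N}
    =\frac1N\sum_i\log\frac{f_0}{\mu}(x_i,v_i)+\frac{U_N+\log Z_N}N
    \longrightarrow\cS(f_0)+\cP(f_0)
  \end{align*}
  in probability under $\mathbb P_N$. Pinsker's inequality gives
  $\cP(f_0)\leq\|W\|_{L^\infty}\eps^2$. With $\kappa=2+\|W\|_{L^\infty}$, it
  follows that uniformly over all events $\mathcal B$,
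  \begin{align}
    \label{eq:transfer}
    \mathbb P_N(\mathcal B)\leq e^{\kappa N\eps^2}\mathbb G_N(\mathcal B)+o(1).
  \end{align}

  Set $\bar\eps^2=(\kappa+3)\eps^2$ and $T_0=\lceil\eps^{-2/3}\rceil$. Let
  $\mathcal B$ be the event that at some integer time $t\in[0,e^{N\eps^2}]$ the
  configuration lies in $\mathcal B_{N,T}$ for some $T\in\{1,\dots,T_0\}$. By the
  invariance of $\mathbb G_N$ and Lemma \ref{lem:cost}, for large $N$,
  \begin{align*}
    \mathbb G_N(\mathcal B)\leq2T_0\,e^{N\eps^2}e^{-(\kappa+2)N\eps^2}.
  \end{align*}
  Hence $\mathbb P_N(\mathcal B)\to0$ by \eqref{eq:transfer}. Any interval
  $I\subset[0,e^{N\eps^2}]$ is covered by at most $1+(|I|+2)/T_0$ of these
  intervals $[t,t+T]$, of total length at most $|I|+2$. Outside $\mathcal B$ we
  add their bounds and obtain the claim.
\end{proof}

\section{Inhomogeneous Equilibria}
\label{sec:inhom}

Near an inhomogeneous equilibrium some particles are trapped, and in dimension
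$d\geq2$ their motion may be chaotic. There is a linear theory in several cases,
see for instance \cite{Des,Wed}, and there are nonlinear results on long finite
intervals for a model with a single Fourier mode \cite{FRS}. We show that damping
in the mean requires no information on the trajectories beyond a spectral
condition. The RAGE theorem has been used in a related way for shear flows in
\cite{LX}.

Let $0\leq V\in C^2(\T^d)$, $H=|v|^2/2+V(x)$ and $\mu=F(H)$. We assume
\eqref{eq:W} with all $W_k\geq0$, and \eqref{eq:F} with $F'<0$. Then $\mu$ is a
stationary solution of
\begin{align}
  \label{eq:inhom}
  \dt f+v\cdot\nabla_xf+(E-\nabla V)\cdot\nabla_vf=0,\qquad E=E[f-\mu],
\end{align}
where $E[h]=-\nabla W*\int h\,dv$. These are the Vlasov-Poisson equations in the
external potential $V-W*\int\mu\,dv$. We define $\cS$ and $w_\delta$ as before
with $e=H$, and $\cP$ with the density of $f-\mu$. By \eqref{eq:Casimir},
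$\cS+\cP$ is again an energy-Casimir functional, and we define admissible
solutions accordingly. Lemmas \ref{lem:split} and \ref{lem:field} hold with the
same proofs, since $V\geq0$ and $\Psi$ is decreasing.

Let $\cH=L^2(|F'(H)|^{-1}dx\,dv)$ and $L=v\cdot\nabla_x-\nabla V\cdot\nabla_v$.
The flow of $L$ preserves $H$, the Lebesgue measure and the class $C_c^1$. Hence
$L$ is skew-adjoint on $\cH$, with core $C_c^1$. The linearization of
\eqref{eq:inhom} is
\begin{align*}
  \dt h=\cL h,\qquad \cL=-LB,\qquad Bh=h+|F'(H)|\,W*\int h\,dv.
\end{align*}
The operator $B\geq1$ is bounded and self-adjoint on $\cH$, and $\cL+L$ is
bounded. Therefore $\cL$ generates a group which is unitary for the equivalent
inner product $\langle B\cdot,\cdot\rangle_\cH$. The role of the Penrose condition
is played by the absence of undamped linear oscillations of the field:
\begin{align}
  \label{eq:spectral}
  \cL h=\lambda h,\quad h\in\cH,\quad\lambda\neq0
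  \qquad\Longrightarrow\qquad E[h]=0.
\end{align}

\begin{thm}[Inhomogeneous Equilibria]
  \label{thm:inhom}
  Assume \eqref{eq:spectral} and let $\eta>0$. For every sufficiently large $T$
  there is $\eps_0>0$ with the following property. If $\eps\leq\eps_0$, every
  admissible solution of \eqref{eq:inhom} with $\cS(f(0))\leq\eps^2$ satisfies
  \begin{align*}
    \sup_{t\geq0}\ \inf_{\bar E\in L^2}\
    \frac1T\int_t^{t+T}\|E(s)-\bar E\|_{L^2}^2\,ds\leq\eta\eps^2.
  \end{align*}
\end{thm}

The stationary field $\bar E$ has to be allowed, because there are other
equilibria near $\mu$.

\begin{proof}[Proof of Theorem \ref{thm:inhom}]
  Since $\cP\geq0$ and $\cP(f(0))\lesssim\eps^2$, we have
  $\cS(f(t))\leq C_2\eps^2$ for all $t$.

  The map $h\mapsto E[h]$ is bounded from $\cH$ to $H^1$, hence compact into
  $L^2$. Let $P_c$ be the projection onto the continuous spectral subspace of
  $\cL$. The RAGE theorem \cite[Theorem XI.115]{RS} states that
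  \begin{align*}
    \sup_{\|h\|_\cH\leq1}\frac1T\int_0^T\|E[e^{t\cL}P_ch]\|_{L^2}^2\,dt
    \longrightarrow0\qquad(T\to\infty).
  \end{align*}
  By \eqref{eq:spectral}, $E[e^{t\cL}(1-P_c)h]$ does not depend on $t$. Hence,
  for all large $T$,
  \begin{align}
    \label{eq:RAGE}
    \inf_{\bar E}\frac1T\int_0^T\|E[e^{t\cL}h]-\bar E\|_{L^2}^2\,dt
    \leq\frac\eta2\qquad\text{whenever }\|h\|_\cH^2\leq2C_2.
  \end{align}

  Fix such a $T$ and suppose that no $\eps_0$ exists. After translations in time
  we obtain $\eps_n\to0$ and solutions $f_n\leq M$ on $[0,T]$, with
  $\cS(f_n(t))\leq C_2\eps_n^2$, which violate the asserted bound on this
  interval. The functions $h_n=(f_n-\mu)/\eps_n$ satisfy
  \begin{align}
    \label{eq:rescaled}
    \dt h_n+Lh_n+E[h_n]\cdot\nabla_v\mu=-\nabla_v\cdot(\eps_nE[h_n]h_n),
  \end{align}
  and $\|\eps_nE[h_n]h_n\|_{L^1}\lesssim\eps_n$ by Lemmas \ref{lem:split} and
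  \ref{lem:field}. Thus $\iint h_n\psi$ is bounded and Lipschitz in $t$,
  uniformly in $n$, for each $\psi\in C_c^1$. Along a subsequence $h_n(t)$
  converges in the sense of distributions to a limit $h(t)$, uniformly in $t$.

  By Lemma \ref{lem:split}, $h_n$ is the sum of a function with squared norm at
  most $2C_2$ in $L^2(w_\delta^{-1})$ and of a function which is
  $O(\eps_n/\delta)$ in $L^1$. Hence $\iint h(t)^2/w_\delta\leq2C_2$ for every
  $\delta$, and $\|h(t)\|_\cH^2\leq2C_2$ by monotone convergence. For $\delta=1$
  the first summand converges weakly in $L^2(w^{-1})$, on which $E[\cdot]$ is
  compact. The field of the second summand is $O(\eps_n^{2/3})$ in $L^2$ by Lemma
  \ref{lem:field}. Therefore $E[h_n(t)]\to E[h(t)]$ in $L^2$ for every $t$, and
  by dominated convergence also in $L^2([0,T]\times\T^d)$.

  Passing to the limit in \eqref{eq:rescaled}, we see that $h$ is a weakly
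  continuous solution of $\dt h=\cL h$ in $\cH$, tested against $C_c^1$. Since
  $C_c^1$ is a core for $L$ and $\cL+L$ is bounded, it follows that
  $h(t)=e^{t\cL}h(0)$. So \eqref{eq:RAGE} applies to $h$, and $f_n$ satisfies the
  asserted bound for large $n$. This is a contradiction.
\end{proof}

In summary, we have shown for perturbations of relative entropy $\eps^2$ that
\begin{itemize}
\item the field is \emph{damped in the mean} from size $\eps$ to size
  $\eps^{4/3}$, for all times and without any regularity;
\item the exponent $4/3$ and the time $\eps^{-2/3}$ after which the averages
  reach this level are \emph{optimal};
\item the same law governs \emph{Newtonian particles} with bounded forces for
  exponentially long times;
\item near \emph{inhomogeneous equilibria}, the absence of linear oscillations
  implies nonlinear damping in the mean.
\end{itemize}
This gives a precise nonlinear form to the suggestion of \cite{Zil} that the
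damping of the field is more robust than scattering. Echo chains determine the
regularity which is needed for scattering, whereas the worst-case mean field at a
given entropy is determined by particle trapping.

\end{document}
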